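\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[textwidth=15.5cm, textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\brho}{\bar\rho}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
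\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Bounding the periodic exponents of spheres at the prime two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Barratt--Mahowald conjecture predicts that the $2$-torsion in the homotopy
groups of $S^{2n+1}$ has exponent $2^n$ or $2^{n+1}$. Selick's upper bound is
about $2^{3n/2}$. The prediction is based on the $v_1$-periodic homotopy groups.

In this paper, we determine the growth of the exponent at every chromatic height.
For each $h \geq 1$, the $v_h$-periodic homotopy groups of $S^{2n+1}$ have
exponent between $2^{n-c}$ and $2^{n+c}$, where $c$ depends only on $h$. The proof
treats the Goodwillie tower of $S^V$ as a functor of the vector space $V$ and
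studies the cofibres of its structure maps.
\end{abstract}

{\small \tableofcontents}

\section{Introduction}

The torsion in the homotopy groups of a fixed sphere is bounded at each prime.
James \cite{James} proved that $4^n$ annihilates the $2$-torsion of
$\pi_*S^{2n+1}$, and Selick \cite{Selick} lowered this to $2^{\lceil 3n/2\rceil}$.
At an odd prime $p$, Cohen, Moore and Neisendorfer \cite{CMN} obtained the sharp
bound $p^n$. The corresponding statement at $2$ is a conjecture of Barratt and
Mahowald (see \cite{CohenCourse}): the exponent should be $2^{n+1}$ for
$n \equiv 1,2 \pmod 4$ and $2^n$ otherwise.

These values come from Mahowald's calculation of the $v_1$-periodic homotopy groups
\cite{Mahowald}. For a general height $h$, Arone and Mahowald \cite{AM} showed that
the $v_h$-periodic homotopy of an odd sphere is assembled from $h+1$ layers of the
Goodwillie tower. Behrens and Rezk \cite{BR} described the result in Morava
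$E$-theory, and Zhu \cite{Zhu} made this explicit at height two. Such descriptions
do not yield the expected exponent, since exponents can multiply in an extension.
To our knowledge, Selick's bound has remained the best one at every height
$h \geq 2$.

Let $2^{\varepsilon_h(n)}$ be the least power of $2$ that annihilates the
$v_h$-periodic homotopy groups of $S^{2n+1}$, with all finite coefficients. We
prove that for each $h \geq 1$ there is a constant $c_h$ such that
\[
n-c_h \ \leq\ \varepsilon_h(n) \ \leq\ n+c_h \qquad \text{for all } n \geq 1 .
\]
Thus the conjectured rate of growth is the correct one at every height. We do not
prove the Barratt--Mahowald conjecture itself. Our constant is not explicit, and we
have no bound for it that is independent of $h$.

We share a point of view with Barnes and Eldred \cite{BE}. They restrict a Goodwillie tower
along $V \mapsto S^V$ to obtain a tower of functors of $V$. They then prove
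convergence for a functor of $V$ by controlling the fibres of its structure maps
and descending from $V=\R^\infty$. We also let $V$ vary. For the upper
bound we study the cofibre of the structure map for $\R^3 \subset \R^{2n+1}$, in
which the terms that would obstruct a vanishing line cancel. For the lower bound we
pass to $\R^\infty$ and descend.

Several other ingredients have a history. Arone \cite{AroneIterates} studied fibres
of suspension maps by orthogonal calculus. Arone, Dwyer and Lesh \cite{ADL} applied
the Segal conjecture to maps between layers of these towers. Bounding torsion by
Adams vanishing lines is a classical device, developed recently by Burklund
\cite{Burklund}, and our handling of extensions follows Hopkins, Palmieri and Smith
\cite{HPS}. The new step is to apply vanishing lines to the endomorphism spectrum
of the cofibre. Each extension between layers then costs only a constant.

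Section \ref{sec:background} collects the results that we quote. In Section
\ref{sec:model} we replace the periodic homotopy type of $S^V$ by the dual of a
bounded below spectrum $\tcal(V)$. This is a form of the theorem of Behrens--Rezk
\cite{BR} and Heuts \cite{Heuts}, and we give a direct proof of the form that we
need. Section \ref{sec:vanishing} contains the main estimate, Theorem
\ref{thm:estimate}. The upper bound is Theorem \ref{thm:upper} and the lower bound
is Theorem \ref{thm:lower}.

\section{Background}\label{sec:background}

In this section we fix notation and state the results that we use. Spectra are
$2$-local, and homology has coefficients in $\F$ unless we say otherwise. We write
$\Map(X,Y)$ for the function spectrum and $X^\vee$ for $\Map(X,\sph)$. A spectrum
has \textbf{finite type} if it is bounded below and its homotopy groups are
finitely generated over $\Z_{(2)}$. The height $h \geq 1$ is fixed, and a
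\textbf{constant} may depend on $h$ but on nothing else.

\subsection{Restricting the Goodwillie tower}\label{sec:towers}

Let $F$ be a reduced homotopy functor from finite based complexes to spectra. Its
Goodwillie tower $\{P_jF\}$ has layers
$(\partial_jF \wedge X^{\wedge j})_{h\Sigma_j}$. For a space-valued functor one
applies $\Omega^\infty$ to this formula, and natural transformations induce
infinite loop maps on the layers \cite{Goodwillie}.

Barnes and Eldred \cite[Section 3]{BE} show that the tower of an analytic functor,
evaluated on $S^V$, is the tower of orthogonal calculus \cite{Weiss} for
$V \mapsto F(S^V)$. What we need is the dependence on $V$. Let $\brho_j$ be the
reduced permutation representation of $\Sigma_j$. The assembly maps
$F(S^V)\wedge S^W \to F(S^{V\oplus W})$ make $\Sigma^{-V}P_jF(S^V)$ a tower of
functors of $V$, with layers
\begin{equation}\label{eq:layers}
V \longmapsto (\partial_jF \wedge S^{V\otimes\brho_j})_{h\Sigma_j}.
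\end{equation}
The assembly map of $X^{\wedge j}$ is given by the diagonal of $S^W$. Hence an
inclusion of vector spaces acts on \eqref{eq:layers} by the inclusion of
representation spheres.

Two families of derivatives will appear. For the identity functor,
$(\partial_j\Id)^\vee$ is the suspension spectrum of the doubly suspended partition
complex, which we call $K_j$. It is a wedge of $(j-1)!$ spheres of dimension $j-1$
\cite{Johnson, AM}. For the functor $F_q=\Sigma^q\Sigma^\infty\Omega^q$, Arone
\cite{AroneSnaith} gives
\[
\partial_jF_q \simeq \Conf_j(\R^q)_+ \wedge S^{-q\brho_j}.
\]
This spectrum is built from finitely many free $\Sigma_j$-cells.

\subsection{Periodic homotopy groups}

Let $L_T$ be localisation at the telescope $T(h)$. The Bousfield--Kuhn functor
$\Phi$ takes based spaces to $T(h)$-local spectra. It preserves fibre sequences,
depends only on highly connected covers, and satisfies
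$\Phi\Omega^\infty \simeq L_T$; see \cite{KuhnGuide}.

\begin{definition}
The \textbf{$v_h$-periodic homotopy groups} of $X$ are the groups
$\pi_*(Z \wedge \Phi X)$, for $Z$ a finite spectrum of type at least $h$. We let
$\varepsilon_h(n)$ be the least $s$ such that $2^s$ annihilates all of these groups
for $X=S^{2n+1}$.
\end{definition}

These are the homotopy groups of $X$ with coefficients in $Z^\vee$, with a $v_h$
self-map inverted. The first part of the next theorem is from \cite{AM} and the
second is from \cite{KuhnTate}. The third holds because the fourth power map of an
iterated loop space of $S^3\langle 3\rangle$ is $2$-locally null
\cite{James, CohenCourse}.

\begin{theorem}\label{thm:periodic}
\leavevmode
\begin{enumerate}
\item For odd $m \geq 3$, the map $\Phi S^m \to \Phi P_{2^h}\Id(S^m)$ is an
equivalence.
\item If a finite group $G$ acts on a $T(h)$-local spectrum $X$, then the norm map
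$L_T(X_{hG}) \to X^{hG}$ is an equivalence.
\item The identity map of $\Phi S^3$ is annihilated by $4$.
\end{enumerate}
\end{theorem}

\subsection{Steinberg summands}

Let $\Delta$ be an elementary abelian $2$-group of rank $k$. The affine group
$\Aff(\Delta)=\Delta \rtimes GL(\Delta)$ permutes the elements of $\Delta$, and so
is a subgroup of $\Sigma_{2^k}$. Write $\brho_\Delta$ for the restriction of
$\brho_{2^k}$.

The Steinberg module $\St_\Delta$ is the top homology of the Tits building. It is
projective of dimension $2^{k(k-1)/2}$. It has the form $\F[GL(\Delta)]e_\Delta$
for an idempotent $e_\Delta \in \Z_{(2)}[GL(\Delta)]$, so that
$e_\Delta N \cong \Hom_{GL(\Delta)}(\St_\Delta,N)$ for a mod $2$ representation
$N$. A spectrum $X$ with an action of $GL(\Delta)$ has a retract $e_\Delta X$. This
construction preserves cofibre sequences and commutes with homology and with
$\Map(W,-)$.

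\begin{definition}
For $b \in \Z$, we define $L(k)_b=e_\Delta(S^{b\brho_\Delta})_{h\Delta}$. In
particular $L(0)_b=\sph$.
\end{definition}

Let $\acal$ be the Steenrod algebra, with Milnor primitives $Q_i$. We call a
spectrum \textbf{$Q_i$-acyclic} if $Q_i$ is an exact differential on its homology.

\begin{theorem}\label{thm:steinberg}
Let $b$ be an odd integer.
\begin{enumerate}
\item If $j$ is not a power of $2$, then
$(K_j \wedge S^{b\brho_j})_{h\Sigma_j}$ is contractible.
\item If $j=2^k$, there is a map
$\Sigma^k e_\Delta Y_{h\Delta} \to (K_j \wedge Y)_{h\Sigma_j}$, natural in the
$\Sigma_j$-spectrum $Y$, which is an equivalence for $Y=S^{b\brho_j}$.
\item The spectrum $L(k)_b$ is $Q_i$-acyclic for $0 \leq i<k$.
\item The map $L(k)_0 \to L(k)_1$ has a homotopy section.
\end{enumerate}
\end{theorem}

\begin{proof}
For $b>0$, the first two parts are due to Arone--Mahowald \cite{AM} and
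Arone--Dwyer \cite{AD}; the map is induced by the inclusion of the Tits building in
the partition complex. The third part for $b>0$ holds because the cohomology is
free over $\acal(k-1)$ \cite{AM}. All of these spectra have finite type, so the
three statements can be checked in homology. The Thom isomorphism for the complex
representation $2\brho_j$ relates $b$ to $b+2$. It is compatible with the map in
part 2 and commutes with each $Q_i$, so the statements extend to $b<0$. The last
part is the Mitchell--Priddy splitting \cite{MP}; see also \cite{Takayasu}.
\end{proof}

\begin{lemma}\label{lem:induced}
Let $\Delta=K \oplus J$ with $J \neq 0$, and let $S \leq GL(\Delta)$ be the
subgroup fixing $K$ pointwise. If $N$ is an $\F[S]$-module with $e_JN=0$, then
$e_\Delta \Ind_S^{GL(\Delta)}N=0$.
\end{lemma}

\begin{proof}
We must show that $\Hom_S(\St_\Delta,N)=0$, and we may assume that $K \neq 0$.
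Choose a complete flag containing $K$. By the Solomon--Tits theorem, $\St_\Delta$
is spanned by the apartments containing this flag. Each of them is a decomposition
of $\Delta$ into lines, of which some span $K$ and the rest span a complement of
$K$. The group $S$ is transitive on complements. Hence $\St_\Delta$ is generated
over $S$ by the image of the product map $\St_K \otimes \St_J \to \St_\Delta$. As a
$GL(J)$-module, the source of this map is a sum of copies of $\St_J$. Every
$S$-linear map to $N$ therefore vanishes on the image.
\end{proof}

\subsection{The Adams tower}

Let $I$ be the fibre of $\sph \to H\F$ and write $I^sX=I^{\wedge s} \wedge X$.

\begin{definition}
For $r,s \geq 0$, a spectrum $X$ is \textbf{$r$-null at $(s,d)$} if the map
$\pi_d(I^{s+r}X) \to \pi_d(I^sX)$ is zero.
\end{definition}

This property passes to retracts and finite wedges, and it is preserved by
increasing $r$.

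\begin{lemma}\label{lem:extension}
Let $X \to Y \to Z$ be a cofibre sequence. If $X$ is $r$-null at $(s,d)$ and $Z$ is
$r'$-null at $(s+r,d)$, then $Y$ is $(r+r')$-null at $(s,d)$.
\end{lemma}

\begin{proof}
The image in $\pi_d(I^{s+r}Y)$ of a class in $\pi_d(I^{s+r+r'}Y)$ maps to zero in
$\pi_d(I^{s+r}Z)$. It therefore comes from $\pi_d(I^{s+r}X)$, and so vanishes in
$\pi_d(I^sY)$.
\end{proof}

For $0 \leq u<t$, the Milnor basis element $P^u_t \in \acal$ has degree
$2^u(2^t-1)$ and square zero. Note that $P^0_t=Q_{t-1}$. The following theorem is
due to Anderson and Davis \cite{AndersonDavis}; see also \cite{MW}.

\begin{theorem}\label{thm:AD}
For each $\delta \geq 2$ there is a number $b$ with the following property. Let $N$
be an $\acal$-module in non-negative degrees on which every $P^u_t$ with $u<t$ and
of degree less than $\delta$ is exact. Then
\[
\Ext_\acal^{s,s+d}(N,\F)=0 \qquad \text{whenever } d \leq (\delta-1)s-b .
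\]
\end{theorem}

\section{A bounded below model for the restricted tower}\label{sec:model}

The Adams tower carries no information about a $T(h)$-local spectrum. In this
section we express $\Phi S^V$ in terms of a bounded below spectrum, to which the
Adams tower can be applied.

\subsection{The comparison map}

Evaluation gives maps $F_{q+1} \to F_q$. The units
$\Omega^q \to \Omega^\infty\Sigma^\infty\Omega^q$ induce compatible
$\Sigma_j$-equivariant maps $\partial_j\Id \to \partial_jF_q$.

\begin{lemma}\label{lem:pro}
Let $R_q$ be the underlying spectrum of the cofibre of
$\partial_j\Id \to \partial_jF_q$. For each $q$, the map $R_{q'} \to R_q$ is null
for all sufficiently large $q'$.
\end{lemma}

\begin{proof}
For $j=1$ the cofibre is trivial. For $j \geq 2$ and $q \geq 2$, evaluate the $j$th
cross effects on spheres of high dimension. By the Hilton--Milnor theorem, the
bottom homotopy group of $\partial_j\Id$ is spanned by the multilinear Whitehead
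products. By Cohen's calculation \cite{CohenHomology}, the Hurewicz map takes these
to iterated Browder brackets. It thereby identifies this group with the top
integral homology group of $\Conf_j(\R^q)$, in degree $(q-1)(j-1)$. The remaining
homology is free and lies in degrees at most $(q-1)(j-2)$. Hence $R_q$ is a finite
spectrum of dimension at most $2-j-q$. For large $q'$, the cells of $R_{q'}$ lie
below the bottom cell of $R_q$.
\end{proof}

If $X$ is a finite complex then $P_lF_q(X)$ is a finite spectrum, since the
derivatives of $F_q$ are finite and free.

\begin{definition}
For a finite based complex $X$, we define
$\tcal_l(X)=\hocolim_q\,(P_lF_q(X))^\vee$.
\end{definition}

\begin{proposition}\label{prop:model}
The cofibre of $\tcal_{j-1}(X) \to \tcal_j(X)$ is naturally equivalent to
$(K_j \wedge (X^\vee)^{\wedge j})_{h\Sigma_j}$. Moreover, there is an equivalence
\[
\Phi P_l\Id(X) \simeq \Map(\tcal_l(X),L_T\sph).
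\]
\end{proposition}

\begin{proof}
Since $\partial_jF_q$ is finite and free, the dual of the $j$th layer of $F_q$ is
\[
\big((\partial_jF_q)^\vee \wedge (X^\vee)^{\wedge j}\big)_{h\Sigma_j}.
\]
By Lemma \ref{lem:pro}, the map
$\hocolim_q(\partial_jF_q)^\vee \to (\partial_j\Id)^\vee=K_j$ is an equivalence.
This gives the first statement.

The functor $P_l$ commutes with postcomposition by $\Omega^q$ and by
$\Omega^\infty$. Applying $\Sigma^q\Phi P_l$ to the units therefore gives a map of
towers
\[
\Phi P_l\Id(X) \lra \holim_q L_TP_lF_q(X)=\Map(\tcal_l(X),L_T\sph).
\]
On the $j$th layer this is the map
\[
L_T(\partial_j\Id \wedge X^{\wedge j})_{h\Sigma_j} \lra
\holim_q L_T(\partial_jF_q \wedge X^{\wedge j})_{h\Sigma_j}.
\]
By Theorem \ref{thm:periodic}(2), we may replace the homotopy orbits on both sides
by homotopy fixed points, which commute with the limit. It then suffices to check
the map on underlying spectra, where it is an equivalence by Lemma \ref{lem:pro}.
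The second statement follows by induction on $l$.
\end{proof}

\subsection{The cofibres of the structure maps}

We now restrict to spheres. Put $\tcal(V)=\Sigma^V\tcal_{2^h}(S^V)$ and
$\tcal(m)=\tcal(\R^m)$. By Section \ref{sec:towers}, this is a contravariant
functor of $V$. It is filtered, with quotients
$(K_j \wedge S^{-V\otimes\brho_j})_{h\Sigma_j}$ for $1 \leq j \leq 2^h$. The
structure maps act on the quotients by the duals of the inclusions of
representation spheres.

\begin{definition}
For odd $m \geq 3$, let $C(m)$ be the cofibre of $\tcal(m) \to \tcal(3)$, and let
$C_k(m)$ be the cofibre of $L(k)_{-m} \to L(k)_{-3}$.
\end{definition}

Proposition \ref{prop:model} and Theorems \ref{thm:periodic}(1) and
\ref{thm:steinberg} give the following.

\begin{corollary}\label{cor:model}
For odd $m \geq 3$, we have $\Sigma^{-m}\Phi S^m \simeq \Map(\tcal(m),L_T\sph)$.
The spectrum $\tcal(m)$ has a filtration with quotients $\Sigma^kL(k)_{-m}$ for
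$0 \leq k \leq h$. The spectrum $C(m)$ has a filtration with quotients
$\Sigma^kC_k(m)$ for $1 \leq k \leq h$. The filtrations are compatible with the
maps $C(m+2) \to C(m)$.
\end{corollary}

\section{Vanishing lines for maps between the layers}\label{sec:vanishing}

The aim of this section is the following estimate. Its constants do not depend on
$m$.

\begin{theorem}\label{thm:estimate}
There are constants $b$ and $r$ with the following property. Let $m \geq 3$ be odd,
$a \geq 0$ and $1 \leq k,l \leq h$. Then $\Map(L(k)_{-a},C_l(m))$ is $r$-null at
$(s,d)$ whenever $d \leq h$ and $s \geq m/2+b$.
\end{theorem}

We will break this function spectrum into pieces indexed by $1 \leq j \leq l$. A
piece of index $j$ has cells down to dimension $-m(2^j-1)$ and a vanishing line of
slope $1/(2^{j+1}-2)$. Multiplying the depth by the slope gives $m/2$ for every
$j$.

\subsection{A uniform vanishing line}

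\begin{proposition}\label{prop:uniform}
For each $j \geq 1$ there are numbers $b$ and $r$ with the following property. Let
$X$ be a connective spectrum of finite type which is $Q_i$-acyclic for
$0 \leq i<j$. Then $X$ is $r$-null at $(s,d)$ whenever $d \leq (2^{j+1}-2)s-b$.
\end{proposition}

\begin{proof}
Call a finite spectrum $Y$ \emph{good} if there are $b$ and $r$ such that the
conclusion holds for $X \wedge Y$, for all such $X$. By Lemma \ref{lem:extension},
the good spectra form a thick subcategory. By the thick subcategory theorem
\cite{HS}, it is enough to find one good spectrum with non-zero rational homology.

We use a construction of J.~Smith. Let $B$ be the quotient of $\acal(j)$ by the
ideal generated by $Q_0,\ldots,Q_j$. This finite Hopf algebra is the double of
$\acal(j-1)$, and it acts on the cohomology of any complex with only even cells.
Let $Z$ be a product of sufficiently many complex projective spaces of sufficiently
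large dimension. The product of the two-dimensional generators then generates a
free $B$-submodule of $H^*Z$. Since $B$ is self-injective, $H^*Z \cong U \oplus B'$
with $B'$ free and non-zero.

By \cite[Appendix C]{Ravenel}, there are an integer $g$ and an idempotent
$\epsilon \in \Z_{(2)}[\Sigma_g]$ such that an $\F$-vector space $N$ has
$\epsilon N^{\otimes g} \neq 0$ exactly when $\dim N \geq \dim H^*Z$. Put
$Y=\epsilon\,\Sigma^\infty (Z_+)^{\wedge g}$. This is a non-zero connective finite
spectrum with only even cells. The module $(H^*Z)^{\otimes g}$ is the
$\Sigma_g$-equivariant sum of $U^{\otimes g}$ and a free $B$-module, and $\epsilon$
annihilates $U^{\otimes g}$. Hence $H^*Y$ is free over $B$.

We show that $Y$ is good. Let $W=X \wedge Y$ and consider $P^u_t$, with $u<t$, of
degree less than $2^{j+1}-1$. If $u=0$, it is exact on $H^*X$ by hypothesis. If
$u \geq 1$, then $u+t \leq j+1$, and it acts on $B$ as $P^{u-1}_t$ acts on
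$\acal(j-1)$. It is therefore exact on $H^*Y$. Filtering the other tensor factor by
degree shows that it is exact on $H^*W$ in both cases. Theorem \ref{thm:AD} now
gives a number $b$, independent of $X$, such that
$\Ext_\acal^{s,s+d}(H^*W,\F)=0$ for $d \leq (2^{j+1}-2)s-b$.

Take $(s,d)$ in this range and $y \in \pi_d(I^{s+1}W)$. The image of $y$ in the
$E_1$-page of the Adams spectral sequence is a cycle, and hence a boundary. So $y$
is the sum of a class that vanishes in $\pi_d(I^sW)$ and a class that lifts to
$I^{s+2}W$. Repeating this, we see that the image of $y$ in $\pi_d(I^sW)$ has
infinite Adams filtration. As $I^sW$ has finite type, this image is zero. Thus $W$
is $1$-null at $(s,d)$.
\end{proof}

\subsection{Decomposing the function spectra}

Let $G$ and $\Delta$ be elementary abelian $2$-groups. Let $\fcal$ be the family of
subgroups of $G \times \Delta$ that meet $\Delta$ trivially. These are the graphs
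of the homomorphisms $\phi \colon H \to \Delta$ with $H \leq G$.

For a finite genuine $G$-spectrum $X$ and a finite genuine $\Delta$-spectrum $Y$,
the $G$-spectrum $(X \wedge Y \wedge E\fcal_+)^\Delta$ has underlying spectrum
$X \wedge Y_{h\Delta}$, by the Adams isomorphism. Passing from fixed points to
homotopy fixed points gives a map
\begin{equation}\label{eq:segal}
(X \wedge Y \wedge E\fcal_+)^{G\times\Delta} \lra
\Map\big((X^\vee)_{hG},(Y_{h\Delta})^\wedge_2\big).
\end{equation}

\begin{lemma}\label{lem:segal}
The map \eqref{eq:segal} is a $2$-completion.
\end{lemma}

\begin{proof}
Both sides are exact in $X$ and in $Y$, so we may take $X=G/H_+$ and
$Y=\Delta/K_+$. The map is then
\[
(\Sigma^\infty B_HK_+)^H \lra \Map\big(\Sigma^\infty BH_+,(\Sigma^\infty BK_+)^\wedge_2\big),
\]
where $B_HK$ is the equivariant classifying space. That this is a $2$-completion is
the form of the Segal conjecture \cite{Carlsson} established by Lewis, May and
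McClure \cite{LMM}.
\end{proof}

\begin{definition}
For $j \geq 1$, a spectrum is of \textbf{class $(j,m)$} if it has finite type, has
no homology below degree $-m(2^j-1)$, and is $Q_i$-acyclic for $0 \leq i<j$.
\end{definition}

Such a spectrum is $Q_0$-acyclic, so its homotopy groups are finite and it is
$2$-complete.

\begin{proposition}\label{prop:pieces}
Let $G$ have rank $k$, let $a \geq 0$ and $l \geq 1$, and let $m \geq 3$ be odd.
Then $\Map((S^{-a\brho_G})_{hG},C_l(m))$ has a filtration with $k+1$ quotients.
Each quotient is a finite wedge, and each summand is the cofibre of a map between
two spectra of class $(j,m)$, for some $1 \leq j \leq l$.
\end{proposition}

\begin{proof}
Let $\Delta$ have rank $l$. Let $Y$ be the cofibre of
$S^{-m\brho_\Delta} \to S^{-3\brho_\Delta}$, as a genuine $\Aff(\Delta)$-spectrum,
so that $C_l(m)=e_\Delta Y_{h\Delta}$. Put
\[
N=(S^{a\brho_G} \wedge Y \wedge E\fcal_+)^{G\times\Delta}.
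\]
The family $\fcal$ is invariant under $GL(\Delta)$, so this group acts on $N$ and
the map \eqref{eq:segal} is equivariant. The spectrum $C_l(m)$ is $2$-complete by
Theorem \ref{thm:steinberg}(3). Hence Lemma \ref{lem:segal} identifies our function
spectrum with the $2$-completion of $e_\Delta N$. We will construct the required
filtration on $e_\Delta N$. It will follow that $e_\Delta N$ is already
$2$-complete.

Filter $\fcal$ by the order of a subgroup, which is one of $1,2,\ldots,2^k$. This
filters $N$, compatibly with the action of $GL(\Delta)$. By isotropy separation,
each quotient is a wedge indexed by the subgroups $\Gamma \in \fcal$ of a given
order. The summand for $\Gamma$ is obtained from $S^{a\brho_G} \wedge Y$ by taking
geometric $\Gamma$-fixed points and then homotopy orbits for
$(G\times\Delta)/\Gamma$.

Let $\Gamma$ be the graph of $\phi \colon H \to \Delta$. Put $K=\phi(H)$ and let
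$j$ be the rank of $\Delta/K$. The summand for $\Gamma$ is the cofibre of
$X_\Gamma(-m) \to X_\Gamma(-3)$, where
\[
X_\Gamma(b)=\big(S^{a(\brho_G)^H} \wedge S^{b(\brho_\Delta)^K}\big)_{h(G\times\Delta)/\Gamma}.
\]
If $j=0$, then $(\brho_\Delta)^K=0$. The map is then an equivalence and the summand
vanishes. This is where we need the cofibre of the structure map, rather than
$L(l)_{-m}$ itself.

Suppose that $j \geq 1$, and choose a complement $J$ of $K$ in $\Delta$. Then
$(G\times\Delta)/\Gamma=J \times (G\times K)/\Gamma$ and
$(\brho_\Delta)^K=\brho_J$. Hence
\[
X_\Gamma(b) \simeq (S^{b\brho_J})_{hJ} \wedge
\big(S^{a(\brho_G)^H}\big)_{h(G\times K)/\Gamma}.
\]
The second factor is connective and of finite type, and $GL(J)$ acts only on the
first. So for $b \in \{-m,-3\}$, the spectrum $X_\Gamma(b)$ has finite type and no
homology below degree $-m(2^j-1)$. For $i<j$, Theorem \ref{thm:steinberg}(3) and
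the K\"unneth formula show that $e_J$ annihilates its $Q_i$-homology.

The group $GL(\Delta)$ permutes the summands. The stabiliser of $\Gamma$ is the
subgroup $S$ fixing $K$ pointwise. Thus the $Q_i$-homology of the wedge of the
spectra $X_{\Gamma'}(b)$, over the orbit of $\Gamma$, is induced from $S$. By Lemma
\ref{lem:induced}, it is annihilated by $e_\Delta$ for $i<j$. Applying $e_\Delta$
to this wedge therefore gives a spectrum of class $(j,m)$. Grouping the summands
into orbits completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Choose $b_0 \geq 0$ and $r_0$ that work in Proposition \ref{prop:uniform} for all
$j \leq h$. If $X$ is of class $(j,m)$, that proposition applies to
$\Sigma^{m(2^j-1)}X$. Hence $X$ is $r_0$-null at $(s,d)$ whenever
\[
d+m(2^j-1) \leq 2(2^j-1)s-b_0 .
\]
This inequality holds for $d \leq h$ and $s \geq m/2+(b_0+h)/2$. The same is then
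true of $\Sigma X$.

By Lemma \ref{lem:extension}, the quotients in Proposition \ref{prop:pieces} are
$2r_0$-null in this range, and the function spectrum there is $2(h+1)r_0$-null.
Finally, $L(k)_{-a}$ is a retract of $(S^{-a\brho_G})_{hG}$.
\end{proof}

\section{Application: The upper bound}\label{sec:upper}

In this section we apply Theorem \ref{thm:estimate} to the endomorphisms of $C(m)$.
We need no information about the attaching maps between its layers.

\begin{theorem}\label{thm:upper}
There is a constant $c$ such that $2^{n+c}$ annihilates the identity map of
$\Phi S^{2n+1}$ for all $n \geq 1$. In particular, $\varepsilon_h(n) \leq n+c$.
\end{theorem}

We deduce this from an unlocalised statement.

\begin{proposition}\label{prop:order}
There is a constant $c'$ such that, for all $n \geq 1$, the identity maps of
$C(2n+1)$ and of $C_k(2n+1)$, for $1 \leq k \leq h$, are annihilated by
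$2^{n+c'}$.
\end{proposition}

\begin{proof}
Let $m=2n+1$ and $R=\Map(C(m),C(m))$. By Corollary \ref{cor:model}, the spectrum
$R$ has a filtration whose $2h^2$ quotients are
\[
\Sigma^{l-k}\Map(L(k)_{-3},C_l(m)) \quad\text{and}\quad
\Sigma^{l-k-1}\Map(L(k)_{-m},C_l(m)),
\]
for $1 \leq k,l \leq h$. Each of these involves at most $h$ desuspensions. By
Theorem \ref{thm:estimate}, each is $r$-null at $(s,0)$ for all $s \geq m/2+b$. By
Lemma \ref{lem:extension}, $R$ is $2h^2r$-null at $(s,0)$ for
$s=\lceil m/2+b\rceil$.

The degree $2$ map of $\sph$ lifts to $I$. Hence, for every $t$, the element
$2^t\cdot\mathrm{id} \in \pi_0R$ lifts to $\pi_0(I^tR)$. For $t=s+2h^2r$ it is
therefore zero, and $t-n$ is a constant. The same argument applies to $C_k(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Corollary \ref{cor:model} gives a cofibre sequence
\[
\Sigma^{-3}\Phi S^3 \lra \Sigma^{-2n-1}\Phi S^{2n+1} \lra
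\Sigma\Map(C(2n+1),L_T\sph).
\]
The identity of the first term is annihilated by $4$, by Theorem
\ref{thm:periodic}(3). That of the last is annihilated by $2^{n+c'}$. We may take
$c=c'+2$.
\end{proof}

\begin{remark}
The argument loses a positive amount of Adams filtration at each extension, and the
number of extensions grows with $h$. This is why it gives no bound for the full
homotopy groups of $S^{2n+1}$.
\end{remark}

\section{Application: The lower bound}\label{sec:lower}

We now show that the growth rate in Theorem \ref{thm:upper} is attained at every
height.

\begin{theorem}\label{thm:lower}
There is a constant $c$ such that $\varepsilon_h(n) \geq n-c$ for all $n \geq 1$.
\end{theorem}

We detect the torsion in Morava $E$-theory of height $h$, with
$E_0=\Z_2[[u_1,\ldots,u_{h-1}]]$. Let $\ocal$ be the completion of the localisation
of $E_0$ at the prime ideal $(2)$. This is a complete discrete valuation ring, flat
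over $E_0$, with uniformiser $2$. Let $\kcal$ be its field of fractions.

\subsection{The Euler class on the layers}

Let $\Delta$ have rank $k$, and put $M_k=E^0L(k)_1$. The ring $E^0B\Delta$ is
finite and free over $E_0$, and $E^1B\Delta=0$. By Theorem \ref{thm:steinberg}(4),
$M_k$ is a summand of $E^0L(k)_0$, which is a summand of $E^0B\Delta$. So $M_k$ is
finite and free, and $E^1L(k)_1=0$.

The Thom isomorphism identifies $E^0L(k)_b$ with $M_k$ for every odd $b$. The map
$L(k)_b \to L(k)_{b+2}$ then induces multiplication by the Euler class $\gamma$ of
$\brho_\Delta \otimes \mathbb{C}$.

\begin{lemma}\label{lem:euler}
Let $1 \leq k \leq h$. Every eigenvalue of $\gamma$ on $M_k \otimes \kcal$ has
valuation $0$ or $1$. The number $r_k$ of eigenvalues of valuation $1$, counted
with multiplicity, is $1$ for $k=1$ and is even for $k \geq 2$.
\end{lemma}

\begin{proof}
Let $\Lambda \cong \F^h$ be the group of $\overline{\kcal}$-points of the
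$2$-torsion subgroup scheme of the formal group of $E$, with coordinate $x$. Then
$E^0B\Delta \otimes \overline{\kcal}$ is the ring of functions on
$\Hom(\Delta^*,\Lambda)$, where $\Delta^*$ is the character group. The Euler class
is the function
\[
\gamma(f)=\prod_{0 \neq \chi \in \Delta^*} x(f(\chi)).
\]
It is non-zero exactly at the injective homomorphisms.

By Proposition \ref{prop:order}, the cofibre $C_k(5)$ is annihilated by a power of
$2$. Hence $\gamma$ is invertible on $M_k \otimes \kcal$. On the other hand, $M_k$
contains $\gamma E^0L(k)_0$, since $L(k)_0 \to L(k)_2$ factors through $L(k)_1$. It
follows that $M_k \otimes \overline{\kcal}$ is the Steinberg summand of the
functions supported on the injective homomorphisms. These form one free
$GL(\Delta)$-orbit for each $k$-dimensional subspace of $\Lambda$. Each orbit
contributes a single eigenvalue, with multiplicity $2^{k(k-1)/2}$.

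The coordinates of the non-zero points of $\Lambda$ are the roots of the
Weierstrass polynomial of $[2](x)/x$. Its constant term has valuation $1$. Its
linear coefficient is a unit of $\ocal$: it is $1$ if $h=1$, and a unit multiple of
$u_1$ modulo $2$ otherwise. So exactly one point $\lambda$ has a coordinate of
valuation $1$, and the other non-zero points have unit coordinates. The eigenvalue
of a subspace has valuation $1$ if the subspace contains $\lambda$, and valuation
$0$ if not. Thus $r_k$ is $2^{k(k-1)/2}$ times the number of $k$-dimensional
subspaces containing $\lambda$.
\end{proof}

\subsection{Descending from infinity}

\begin{proposition}\label{prop:descent}
There is a constant $b$ such that $E^*C(2n+1) \otimes \ocal$ has an element of
order at least $2^{n-b}$ for all $n \geq 1$.
\end{proposition}

\begin{proof}
The filtration of Corollary \ref{cor:model} gives a spectral sequence $D_r(n)$
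converging to $E^*C(2n+1) \otimes \ocal$. It has $h$ columns. We grade it modulo
$2$, so that every differential changes the parity. Put $N_k=M_k \otimes \ocal$.
Since $\gamma$ is injective on $N_k$, we have
\[
D_1(n)=\bigoplus_{k=1}^h \gamma^{1-n}N_k/N_k ,
\]
with the $k$th summand in parity $k+1$. The maps $D_1(n) \to D_1(n+1)$ are the
inclusions. Let $D_r(\infty)$ be the colimit spectral sequence.

Split $N_k$ as $N_k' \oplus N_k''$, with $\gamma$ topologically nilpotent on $N_k'$
and invertible on $N_k''$. By Lemma \ref{lem:euler}, $N_k'$ has rank $r_k$, and the
eigenvalues of $\gamma/2$ on $N_k' \otimes \kcal$ are units. So $\gamma/2$ is an
automorphism of some lattice in $N_k' \otimes \kcal$. Two facts follow.
\begin{enumerate}
\item The $k$th summand of $D_1(\infty)$ is isomorphic to $(\kcal/\ocal)^{r_k}$.
\item There is a constant $b_1$ such that, for all $n$, each of the submodules
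$D_1(n)$ and $D_1(\infty)[2^n]$ contains $2^{b_1}$ times the other. Here $A[2^n]$
denotes the $2^n$-torsion of $A$.
\end{enumerate}

Every page $D_r(\infty)$ is an Artinian $\ocal$-module, so it is the sum of a
module of finite length and some number of copies of $\kcal/\ocal$. The difference
between the numbers of copies in the two parities is unchanged by taking homology.
On the first page it is $\pm\sum_k(-1)^kr_k$, which is odd by Lemma
\ref{lem:euler}. Hence $D_\infty(\infty)$ contains a copy of $\kcal/\ocal$.

To descend, consider the abelian category of sequences $(A_n)_{n \geq 1}$ of
$\ocal$-modules, modulo the Serre subcategory of sequences annihilated by a single
power of $2$. The functor $A \mapsto (A[2^n])_n$ from Artinian modules to this
category is exact. Indeed, its failure to be exact is measured by the modules
$A/2^nA$, which are annihilated by a power of $2$ independent of $n$. The second
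fact above says that the maps $D_1(n) \to D_1(\infty)$ induce an isomorphism
\[
(D_r(n))_n \cong (D_r(\infty)[2^n])_n
\]
for $r=1$. These maps commute with the differentials, so exactness gives the same
isomorphism for every $r$. For $r=h$ we have reached the last page. Thus
$D_\infty(n)$ has an element of order at least $2^{n-b}$, for a constant $b$, and
so does the abutment.
\end{proof}

It remains to pass from $E$-cohomology to periodic homotopy groups.

\begin{lemma}\label{lem:detect}
Let $m \geq 3$ be odd. If $2^s$ annihilates the $v_h$-periodic homotopy groups of
$S^m$, then it annihilates $E^*\tcal(m)$.
\end{lemma}

\begin{proof}
Consider the natural map $L_T(\Map(X,L_T\sph) \wedge E) \to \Map(X,E)$. Suppose
that $X=Y_{hG}$, for a finite spectrum $Y$ with an action of a finite group $G$. By
Theorem \ref{thm:periodic}(2), the map is an equivalence, both sides being
$L_T(Y^\vee \wedge E)_{hG}$. By Proposition \ref{prop:model}, it is then an
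equivalence for $X=\tcal(m)$. For a finite spectrum $Z$ of type $h$, Corollary
\ref{cor:model} now gives
\[
Z \wedge \Map(\tcal(m),E) \simeq Z \wedge E \wedge \Sigma^{-m}\Phi S^m ,
\]
as the right hand side is already $T(h)$-local. Writing $E$ as a filtered colimit
of finite spectra, we see that the homotopy groups of this spectrum are filtered
colimits of $v_h$-periodic homotopy groups of $S^m$. They are therefore annihilated
by $2^s$.

The spectrum $\Map(\tcal(m),E)$ is $K(h)$-local. So it is the homotopy limit of its
smash products with a tower of generalised Moore spectra of type $h$
\cite{HoveyStrickland}. These smash products have finite homotopy groups, because
$E^*\tcal(m)$ is finitely generated over $E_*$. Hence $E^*\tcal(m)$ is the inverse
limit of groups annihilated by $2^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Lemma \ref{lem:detect} and Theorem \ref{thm:periodic}(3), the module
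$E^*\tcal(2n+1)$ is annihilated by $2^{\varepsilon_h(n)}$ and $E^*\tcal(3)$ is
annihilated by $4$. So $2^{\varepsilon_h(n)+2}$ annihilates $E^*C(2n+1)$.
Proposition \ref{prop:descent} gives $\varepsilon_h(n)+2 \geq n-b$.
\end{proof}

Combining Theorems \ref{thm:upper} and \ref{thm:lower} gives the result stated in
the introduction.

\begin{corollary}
For every $h \geq 1$, the difference $\varepsilon_h(n)-n$ is bounded as $n$ varies.
\end{corollary}

\end{document}
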